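\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\e}{\epsilon}
\newcommand{\bk}{{\bf k}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pf}{\noindent\textit{Proof}. }
\newcommand{\epf}{\hfill$\square$\par\medskip}

\begin{document}
\title{Connected GUE correlators in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a subtraction-free formula for connected GUE correlators. From it we evaluate their coefficients, the numbers of ribbon graphs with prescribed bounded valencies, in closed form up to a factor $1+o(1)$ as the genus tends to infinity. The estimate is uniform in the number of vertices. In particular, it gives the asymptotics of the numbers of triangulations, and of all other polygon numbers, in every regime of growing genus.
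\end{abstract}

\section{Introduction}
\subsection{Formulation of the main result}

Let $M$ be a random Hermitian $N\times N$ matrix with density proportional to $e^{-\frac12\tr M^2}$. For a finite sequence $\bk=(k_j)\neq0$ of nonnegative integers put $k=\sum k_j$ and $E=\frac12\sum jk_j$, and assume $E\in\Z$. The connected correlator is the polynomial
\begin{equation}\label{corr}
\Big\langle\prod_j(\tr M^j)^{k_j}\Big\rangle_c=\sum_{g\ge0}n_g(\bk)\,N^f,\qquad f=E-k+2-2g .
\end{equation}
Here $n_g(\bk)$ is the number of connected labelled ribbon graphs of genus $g$ with $k_j$ vertices of valency $j$. Such a graph has $f$ faces.

Dubrovin and Yang \cite{DY} expressed the generating series of the $k$-point correlators as a sum over $S_k$ of traces of products of an explicit $2\times2$ matrix series. This determines every $n_g(\bk)$. However, the $k!$ summands have poles and cancel each other, so the formula does not show the size of $n_g(\bk)$ when $k$ grows. The problem of large $g$ and large $k$ asymptotics is raised at the end of \cite[Sect.\,4]{DY}. We replace the sum over $S_k$ by a sum of positive terms (Theorem \ref{exact}), and then reduce it, up to a factor $1+o(1)$, to a single explicit term.

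Fix a finite set $D\subset\{3,4,\dots\}$. For $s\in\mathbb R_{>0}^D$ put $\phi(\lambda)=\sum_{j\in D}s_j\lambda^{j-1}$, and let $\phi_l$ be the coefficient of $\xi^l$ in $\phi(v+a\xi+a\xi^{-1})$. The equations
\begin{equation}\label{planar}
v=\phi_0,\qquad a^2=x+a\phi_1
\end{equation}
define power series $v(x)$ and $w(x)=a^2$ without constant terms. Let $x_c=x_c(s)$ be the radius of convergence of $w$. For $0<x<x_c$ define $z=z(x)>0$ and $A=A(x)$ by
\begin{equation}\label{zA}
\sigma(x,z):=\sum_{l\ge1}\frac{\phi_l}{a}\,\frac{\sinh(lz/2)}{\sinh(z/2)}=1,\qquad A(x)=\int_x^{x_c}z(x')\,dx' .
\end{equation}
Write $\sigma_z$ for $\partial\sigma/\partial z$ at $z=z(x)$, and $\Gamma^*(y)=\Gamma(y)/(\sqrt{2\pi}\,y^{y-1/2}e^{-y})$.

\begin{theorem}\label{main}
Fix $D$ and $\delta_0>0$. Let $\bk\in\Z^D$ satisfy $k_j\ge\delta_0k$ for all $j\in D$, and let $g\ge2$, $f\ge1$.

1) On the set $s>0$, $0<x<x_c(s)$ the function
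$$\mathcal F(x,s)=-(2g-2)\log A-f\log x-\sum_jk_j\log s_j$$
attains its minimum.

2) Evaluate all quantities at a minimum point, and put
$$\rho=\frac{(2g-2)x}{A},\qquad H=\det\Big(\frac{\partial^2\mathcal F}{\partial\log s_i\,\partial\log s_j}\Big)_{i,j\in D}.$$
Then, as $g\to\infty$, uniformly in $\bk$,
\begin{equation}\label{asym}
n_g(\bk)\sim\frac{\prod_jj^{k_j}k_j!}{E^2}\cdot\frac{a\,(v+a\cosh\frac z2)^2}{\pi^{3/2}\sqrt{\sigma_z}}\cdot
\frac{\Gamma(2g-\frac12)\,A^{\frac12-2g}\,x^{-f}\,s^{-\bk}}{\Gamma^*(\rho)\,\Gamma^*(f)\,\sqrt{(2\pi)^{|D|}H}} .
\end{equation}
\end{theorem}

No relation between $g$ and $k$ is imposed beyond $f\ge1$. The theorem thus covers everything from arbitrarily slowly growing genus to graphs with one face. For $D=\{b\}$ the condition on $k_j$ is void, and we get all the polygon numbers of \cite{DY}; see Sect.\,\ref{s5}.

\begin{remark}\rm
For fixed $g$, asymptotics in $k$ are known for many families and involve the Painlev\'e I constants \cite{BC,BGH,GXYZ}. For genus proportional to the size, the best previous results known to us are those of Budzinski and Louf on triangulations \cite{BL1} and bipartite maps \cite{BL2}. They are accurate up to a factor $e^{o(k)}$. Gao \cite{Gao} treated cubic graphs with $f$ of order $\log k$, up to a constant factor. Zhao \cite{Zh} derived large genus asymptotics for ordinary graphs and one-face ribbon graphs from the formula of \cite{DY}. Elvey Price, Fang, Louf and Wallner \cite{EFLW} covered all genera for maps with one polygon, where the recursion is linear. Like them, we read a positive recursion as a random walk. The function $A$ is the instanton action of the matrix model. Its role in the growth of the genus expansion was predicted by David \cite{Da} and by Mari\~no, Schiappa and Weiss \cite{MSW}.
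\end{remark}

\begin{remark}\rm
The asymptotic formula is not proved here for unbounded valencies, for valencies $1$ and $2$, or when a valency occurs with vanishing frequency. We give no rate of convergence.
\end{remark}

\subsection{String equations and labelled trees}

Let $u_t$, $t\in\frac12\Z$, be variables. Consider paths on $\frac12+\Z$ with steps $+1,0,-1$. A level step at height $t$ has weight $u_t$, a step from $t+\frac12$ down to $t-\frac12$ has weight $u_t$, and an up step has weight $1$. Let $\mathcal P_{j,t}$ be the set of paths with $j-1$ steps that go from $t$ to $t$ if $t\notin\Z$, and from $t+\frac12$ to $t-\frac12$ if $t\in\Z$. Put $\Phi_t(u)=\sum_js_j\sum_{\pi\in\mathcal P_{j,t}}{\rm weight}(\pi)$. The string equations of \cite{BIZ} are
\begin{equation}\label{string}
u_t=(N+t)\,\e\,{\bf 1}_{t\in\Z}+\Phi_t(u).
\end{equation}
We also need the polynomial
$$\mathcal R=u_0\big[u_{-1}+u_1+(u_{-1/2}+u_{1/2})^2\big].$$

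Iterating \eqref{string} inside $\mathcal R$ produces \emph{labelled trees}. The root carries one of the six ordered monomials of $\mathcal R$. Every other vertex has a label $t$. It is either a \emph{leaf}, which requires $t\in\Z$, or it carries a valency $j$ and a path from $\mathcal P_{j,t}$. A vertex that is not a leaf has one child labelled $t'$ for each factor $u_{t'}$ of its monomial.

\begin{theorem}\label{exact}
For all $N\ge1$ and all $\bk$, with arbitrary valencies $j\ge1$,
$$\Big\langle\prod_j(\tr M^j)^{k_j}\Big\rangle_c=\frac{\prod_jj^{k_j}k_j!}{4E(E+1)}\sum_T\ \prod_{{\rm leaves}\ \ell}\big(N+{\rm label}(\ell)\big).$$
The sum is over the trees with $k_j$ vertices of valency $j$ and all labels greater than $-N$.
\end{theorem}

This is a short consequence of \eqref{string} and of a formula in \cite{DY}. Tree interpretations of the string equations are due to \cite{BDG} in genus zero and to \cite{FG} for unfixed genus.

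The proof of Theorem \ref{main} rests on the positivity of this sum. The dominant trees have one long branch, along which the labels climb and \eqref{string} becomes linear. Such a branch links the explicit case $N=1$ to $N$ of order $k$, which settles $g\asymp k$. The range $g=o(k)$ then follows by analytic continuation to $x=x_c$.

\paragraph{Organization of the paper.} In Sect.\,\ref{s2} we prove Thm.\,\ref{exact} and study the linearized string equations. In Sect.\,\ref{s3} we prove Thm.\,\ref{main} when $x$ stays away from $x_c$, and in Sect.\,\ref{s4} when $x$ is near $x_c$. Sect.\,\ref{s5} contains examples. Facts on the planar limit are proved in the Appendix.

\section{Linearizing the string equations}\label{s2}
\subsection{Trees. Proof of Thm.\,\ref{exact} and of Part 1) of Thm.\,\ref{main}}

Put $V(\lambda)=\frac12\lambda^2-\sum s_j\lambda^j/j$. Let $\lambda p_n=p_{n+1}+v_np_n+w_np_{n-1}$ be the recursion of the monic orthogonal polynomials for the weight $e^{-V/\e}$, understood as formal series in $s$. Integration by parts shows that $V'p_n$ has coefficient $0$ at $p_n$ and coefficient $n\e$ at $p_{n-1}$. These are equations \eqref{string} for $u_t=w_{N+t}$, $u_{t+1/2}=v_{N+t}$, $t\in\Z$.

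The unique formal solution of \eqref{string} is the sum over trees. It has $u_{-N}=0$, since $u_t$ divides $\Phi_t$ for $t\in\Z$. For $t>-N$, a monomial of $\Phi_t$ containing a label $\le-N$ contains $u_{-N}$. So such labels can be omitted, and the two solutions agree.

In the ensemble with density $e^{-\tr V(M)/\e}$ one has \cite[Sect.\,2.2 and App.\,A.2]{DY}
\begin{equation}\label{var}
w_N={\rm Var}(\tr M),\quad v_N=\mathbb E_{N+1}\tr M-\mathbb E_N\tr M,\quad \mathcal R={\rm Var}(\tr M^2).
\end{equation}
The first and third are the functions $\Omega_{0;0}$ and $\Omega_{1;1}$ of \cite{DY}. By scaling, inserting $\tr M^2$ into a connected correlator multiplies it by its total degree. With $m=E-k=f+2g-2$ we get
\begin{equation}\label{coef}
[\e^{m+2}N^fs^\bk]\,\mathcal R=\frac{4E(E+1)}{\prod j^{k_j}k_j!}\,n_g(\bk).
\end{equation}
Theorem \ref{exact} follows. \epf

From now on only valencies in $D$ occur. Put $b=\max D$ and $p=\gcd\{j-2:j\in D\}$. Let $d=p$ if $p$ is odd and $d=p/2$ if $p$ is even. Labels will be called \emph{sites}, of type $w$ if they are integers and of type $v$ otherwise. If $p$ is even, then $v\equiv0$ and the sites of type $v$ are discarded.

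Write $u_t=\sum_ic_i(N+t)\e^i$. The polynomials $c_i(y)$ depend on the type of $t$, which we omit from the notation. They have the following properties.
\begin{itemize}
\item[(T1)] The coefficients of $c_i$ in $y$ and $s$ are nonnegative, by \eqref{var} and \eqref{corr}. For type $w$, $c_i(0)=0$.
\item[(T2)] The \emph{order} $i$ is the number of leaves. We have $2i=\sum(j-2)k_j+2$ for type $w$ and $2i=\sum(j-2)k_j+1$ for type $v$. So for each type $i$ lies in one residue class mod $d$.
\item[(T3)] Reflecting and reversing paths shows that \eqref{string} and $\mathcal R$ are invariant under $(t,N,\e)\mapsto(-t,-N,-\e)$. Hence $c_i(-y)=(-1)^ic_i(y)$.
\item[(T4)] Let $U(x)=\sum U_ix^i$ be $w(x)$ or $v(x)$, according to the type. The coefficient of $y^i$ in $c_i$ is $U_i$. That of $y^{i-l}$ is at most $U_i\binom il(Ci)^l$, since the labels in a tree of order $i$ differ by at most $Ci$.
\end{itemize}

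Let $\lambda_0$ be the positive zero of $V'$. Write $\sigma(x,z)=\sum_rq_re^{rz}$, where $r$ runs over the sites with $|r|\le\frac b2-1$. Fix $j_0\in D$. Let $\mathbb T$ be the torus of angles $(\vartheta_j)_{j\in D}$ with $\vartheta_{j_0}=0$. It has $(j_0-2)/p$ points at which $e^{i\langle\vartheta,\bk\rangle}=1$ for all $\bk\in\Z^D$ with $\sum(j-2)k_j=0$. Let $|\vartheta|$ be the distance to these points.

\begin{lemma}\label{pl}
a) $U(x_c)$ is finite, $\sigma(x,0)<1$ for $x<x_c$, and $x_c(s)$ is analytic. Near $x_c$ the functions $v,w,z^2$ are analytic in $s$ and $\tau=\sqrt{x_c-x}$. Moreover $1-\sigma(x,0)\asymp\tau$, $z\asymp\sigma_z\asymp\tau^{1/2}$ and $A\asymp\tau^{5/2}$.

b) For $0<x\le x_c$ we have $q_r=q_{-r}>0$. At the constant configuration $u=U(x)$,
$$\partial\Phi_t/\partial u_{t+r}=q_r\,\theta_t/\theta_{t+r},$$
where $\theta_t=\sqrt{u_t}$ for type $w$ and $\theta_t=1$ for type $v$.

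c) $z'<0$. The function $\Lambda=we^z$ and the probabilities $\pi_r=q_re^{rz}$ are analytic on $[0,x_c)$, and $\sum r\pi_r=\sigma_z>0$. At $x=0$,
$$\Lambda=\lambda_0^2,\quad \pi_r=s_{2r+2}\lambda_0^{2r},\quad \sigma_z=\tfrac12|V''(\lambda_0)|,\quad A=A_0:=V(\lambda_0).$$

d) The series $w$ contains every monomial $x^{1+E-k}s^\bk$ with $E\in\Z$. There is $i_1$ such that $|U_{i_1}(se^{i\vartheta})|\le U_{i_1}(s)-c|\vartheta|^2$ for type $w$. The radius of convergence of $U(x;se^{i\vartheta})$ is at least $x_c+c|\vartheta|^2$.
\end{lemma}

The proof is in the Appendix. Here and below $c,C$ are positive constants, uniform for $s$ in compact subsets of $\mathbb R^D_{>0}$.

\medskip
\noindent\textit{Proof} of Part 1) of Thm.\,\ref{main}.
Both $\mathcal F$ and the right side of \eqref{asym} are invariant under $x\mapsto\kappa x$, $s_j\mapsto\kappa^{1-j/2}s_j$. So we may assume $\sum s_j=1$, that is, $\lambda_0=1$. Then $A\le\frac12$. Also $x\le w\le C$, because $s_ja^{j-2}\le\sigma(x,0)\le1$.

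Thus each term of $\mathcal F$ is at least $-Ck$, while $\mathcal F\le Ck$ at a fixed point. On the set $\mathcal F\le Ck$ we get $s_j\ge c$, and for given $g,\bk$ the quantities $x$ and $A$ are bounded below. The minimum is therefore attained. \epf

The minimum is a critical point, $s$ stays in a fixed compact set, and
\begin{equation}\label{crit}
xz/A=f/(2g-2).
\end{equation}
We shall prove \eqref{asym} at any critical point with $s$ in a compact set. It suffices to do so along subsequences, and we pass to them freely.

\subsection{An approximate solution}\label{wkb}

Until the end of Sect.\,\ref{s3}, $m$ is a large parameter and $\e\asymp1/m$. All arguments of $U$ satisfy $|x|\le x_c-\eta$ for a fixed $\eta>0$. Let $K=\lfloor\delta m\rfloor$ with $\delta$ small enough, and let $\bar u_t$ be the series $u_t$ truncated after order $K$. By (T1), (T3), (T4) and $U_i\le Cx_c^{-i}$, with $x=(N+t)\e$,
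\begin{equation}\label{back}
\bar u_t=U(x)+O(\e^2),\qquad \bar u_t/x=w(x)/x+O(\e^2)\ \text{ for }t\in\Z .
\end{equation}

Let $P_{tt'}=\frac{\partial\Phi_t}{\partial u_{t'}}(\bar u)$. For $t\le t'$ put $h_{tt'}=\prod\bar u_l$, the product over integers $t\le l<t'$. Define $B$ by
$$P_{tt'}=h_{tt'}B_{tt'}\quad(t\le t'),\qquad B_{tt'}=P_{tt'}h_{t't}\quad(t\ge t').$$
A path of $\Phi_t$ that reaches $t'>t$ must come down through every such $l$. Hence $B_{tt'}$ is a polynomial in $s$ and the nearby $\bar u$'s, with nonnegative coefficients. By Lemma \ref{pl}\,b), at a constant configuration $B_{t,t+r}\Lambda^r=\pi_r$.

For $y>0$ and $x=y\e$ put
\begin{equation}\label{psi}
\psi(y)=\sqrt{\frac{\e\,w}{4\pi\sigma_z}}\ \frac{e^{-A(x)/\e}}{\Gamma^*(y)} .
\end{equation}
Let $\psi_t=\psi(N+t)$ for type $w$ and $\psi_t=\psi(N+t+\frac12)/\sqrt\Lambda$ for type $v$.

\begin{lemma}\label{Y}
Let $N\ge0$. For $-c\le x=(N+t)\e\le x_c-\eta$ there are numbers
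$$Y_t=\big(\sigma_z^{-1/2}+O(\e)\big)\exp\Big(\frac1\e\int_0^x\log\Lambda\Big)$$
such that $\sum_{t'}B_{tt'}Y_{t'}=(1+O(\e^2))Y_t$. For $-N<t\le t'$,
\begin{equation}\label{gauge}
h_{tt'}Y_t/Y_{t'}=(1+O(\e))\,\psi_t/\psi_{t'} .
\end{equation}
\end{lemma}

\pf Put $\chi_t=(-1)^{2t}$ and try the amplitude $\beta(x)+\e\chi_t\beta_1(x)$. By \eqref{back}, the terms of order $\e$ give
$$\sigma_z\beta'+\gamma_0\beta+\chi_t\Big[\gamma_1\beta-\Big(1-\sum\pi_r\chi_r\Big)\beta_1\Big]=0,$$
where $\gamma_0,\gamma_1$ are analytic on $[0,x_c)$. We have $\sigma_z>0$. If type $v$ is present, then $\sum\pi_r\chi_r<1$, also at $x=0$. So there is an analytic solution with $\beta>0$.

To identify $\beta$, take $x>0$ and use the kernel $\tilde P_{tt'}=P_{tt'}\theta_{t'}/\theta_t$. It is symmetric. Indeed, let $\mathcal A$ be the weighted sum over closed paths of length $j$ with factors $s_j/j$. Then $\Phi_t=\theta_t^2\,\partial\mathcal A/\partial u_t$. Expand
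$$\tilde P_{t,t+r}=q_r(x+r\e/2)+\e\,e_r^{t}+O(\e^2),$$
where $e^t_r$ depends on $x$, $r$ and the type of $t$. Symmetry gives $e_r^t=e_{-r}^{t+r}$, and (T3) gives $e_{-r}^t=-e_r^t$. So $e_r^t$ averages to zero over the types.

In this normalization our solution is $(\beta+O(\e))e^{-A/\e}$, up to a constant. The terms of order $\e$, averaged over the types, give
\begin{equation}\label{transport}
\sigma_z\beta'+\tfrac12(\sigma_{xz}+\sigma_{zz}z')\beta=0 .
\end{equation}
Thus we may take $\beta=\sigma_z^{-1/2}$.

For \eqref{gauge}, write $\bar u_l=(N+l)\e\,(w/x+O(\e^2))$. The product of the factors $N+l$ is a ratio of Gamma functions. The product of the factors $w/x$ is evaluated by the Euler--Maclaurin formula. Since $\log\Lambda-\log(w/x)=z+\log x$, the result is \eqref{gauge}. \epf

\subsection{The Green function}

Fix an integer $L$. Let $G_{tt'}$ be the sum of the products of $P$ along all sequences of sites from $t$ to $t'$ in which every term except possibly the last satisfies $|\cdot|<L$. A site with $|t'|\ge L$ is an \emph{exit}. We regard $G_{tt'}$ as a series $\sum_jG_{tt'}[j]\e^j$, with norm $\|G_{tt'}\|=\sum_j|G_{tt'}[j]|\e^j$. If $N=0$, only positive sites contribute and all terms are nonnegative.

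The root is treated as an extra starting site $*$, placed at $0$, with $u_*=\mathcal R$ and $P_{*t}=\frac{\partial\mathcal R}{\partial u_t}(\bar u)$. The row $B_{*t}$ is again polynomial. At a constant configuration,
$$\sum_tB_{*t}\Lambda^t=\mu:=4(v+a\cosh\tfrac z2)^2 ,$$
and $\mu$ is analytic and positive on $[0,x_c)$. Put $\psi_*=\mu\psi_0$.

For $x=y\e$ let
$$I(y,\e)=\frac{A+xz}\e,\qquad \Sigma(y,\e)=\frac{A+xz-x^2z'}\e .$$
Then $I$ and $-\Sigma$ are the first two derivatives of $-A(y\e)/\e$ in $\log\e$. Both $I$ and $\Sigma$ are $\asymp m$.

\begin{lemma}\label{green}
Let $N=\rho e^{i\varphi}$ with $|\varphi|\le\pi$, and let the couplings be $s_je^{i\vartheta_j}$. Put $x_t=(\rho+|t|)\e$, and assume $x_{L+b}\le x_c-\eta$. Evaluate $A$ and $\psi$ at the real data $\rho,s$.

1) For all $t,t'$, $\ \|G_{tt'}\|\le m^Ce^{(A(x_{t'})-A(x_t))/\e}$.

2) Let $\varphi=\vartheta=0$. Suppose $N=0<t<L$, or else $N>0$, $t=*$, $L\asymp m$. Then $\|G_{tt'}\|\le C\psi_t/\psi_{t'}$ for $t'\ge L$, and
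$$\sum_{t'\ge L}G_{tt'}\psi_{t'}=(1+O(\e))\,\psi_t .$$

3) If $L\asymp m$, $\rho\ge c/\log m$ and $t'\ge L$, then
$$\|G_{*t'}\|\le C\,\frac{\psi_*}{\psi_{t'}}\exp\big(-c\varphi^2\rho\log(2+m/\rho)-cm|\vartheta|^2\big).$$

4) Let $N=0$, $\vartheta=0$, $t>0$, $L-t\asymp m$ and $t'\ge L$. Put $\bar\jmath=I(t,\e)-I(L,\e)$ and $\Xi=\Sigma(L,\e)-\Sigma(t,\e)$. Then $\Xi\asymp m$. Uniformly in $j$ in the residue class allowed by {\rm(T2)},
$$G_{tt'}[j]\,\e^j=\frac{\psi_t}{\psi_{t'}}\,\frac d{\sqrt{2\pi\Xi}}\Big(\varpi_{t'-L}\,e^{-(j-\bar\jmath)^2/2\Xi}+o(1)\Big).$$
Here $\varpi$ is a probability distribution, positive at all reachable exits. It depends only on $L\e$ and $s$, and does so continuously.
\end{lemma}

\pf Let $W_t=\exp\int_0^t\log\Lambda(x_l)\,dl$ and $\hat B_{tt'}=\|B_{tt'}\|W_{t'}/W_t$. Let $\hat G$ be the Green function of $\hat B$. By (T1) and \eqref{back}, $\hat B_{t,t+r}\le\pi_r(x_t)+O(\e)$. The drift of $\pi$ is positive, so
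$$\sum_r\hat B_{t,t+r}e^{-\alpha r}\le1-c\alpha+C\e\qquad(0\le\alpha\le\alpha_0).$$
Use $e^{-\alpha t}$ as a supersolution, first with $\alpha$ a large multiple of $\e$ and then with $\alpha=\alpha_0$. This gives
\begin{equation}\label{Ghat}
\sum_{|t'|\ge L}\hat G_{tt'}\le C,\qquad\sum_{t'}\hat G_{tt'}\le Cm,\qquad\hat G_{tt'}\le Ce^{\alpha_0(t'-t)} .
\end{equation}
For $t\le t'$ we have $G_{tt'}=h_{tt'}G^B_{tt'}$, where $G^B$ is the Green function of $B$. Hence
\begin{equation}\label{Gh}
\|G_{tt'}\|\le\|h_{tt'}\|\,\hat G_{tt'}\,W_t/W_{t'} .
\end{equation}

1) By \eqref{back}, the right side of \eqref{Gh} is at most $m^C\exp(-\int_t^{t'}z(x_l)\,dl)$. The integral is at least $|A(x_t)-A(x_{t'})|/\e$. For $t'<t$ use (T3).

2) The inequality follows from \eqref{Gh} and \eqref{gauge}. For the equality, redefine $Y_t=0$ for $t<-\sqrt m$; this is unnecessary if $N=0$. Then $|Y_t/Y_0|\le CW_t$. Iterating $Y=BY+{\rm residual}$ gives
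$$Y_t=\sum_{t'\ge L}G^B_{tt'}Y_{t'}+\sum_{|t'|<L}G^B_{tt'}\,{\rm residual}_{t'} .$$
The residual is $O(\e^2Y_{t'})$ except near the cut, where $\hat G_{tt'}\le Ce^{-\alpha_0\sqrt m}$. By \eqref{Ghat} the last sum is $O(\e Y_t)$. Now apply \eqref{gauge}. For $t=*$ apply the row $B_{*t}$ first.

3) All the decay comes from $h_{0t'}$. By (T1), $\|\bar u_l\|$ is at most $|N+l|/(\rho+l)$ times its value at the real data. Moreover
$$\prod_{0\le l<L}\frac{|N+l|}{\rho+l}\le\exp\Big(-c\varphi^2\sum_{l<L}\frac{\rho l}{(\rho+l)^2}\Big)\le e^{-c\varphi^2\rho\log(2+m/\rho)} .$$
For $L/2\le l<L$, Lemma \ref{pl}\,d) and (T4) show that $\|\bar u_l\|$ is also at most $1-c|\vartheta|^2+C\e^2$ times its real value. Take the geometric mean of the two resulting bounds.

4) The kernel $B_{tt'}Y_{t'}/Y_t$ is nonnegative. Its row sums are $1+O(\e^2)$, and it is within $O(\e)$ of $\pi_{t'-t}(x_t)$. Condition on the first passage above $L-\ell$, with $\ell$ fixed. As $m\to\infty$, the rest of the passage becomes a random walk with step law $\pi(L\e)$. This walk is aperiodic and has bounded steps and positive drift. By the renewal theorem \cite[Ch.\,XI]{Fe}, its overshoot law has a limit $\varpi$ as $\ell\to\infty$. The limit is positive at all exits, since the longest step has positive probability. Thus
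$$G_{tt'}=(\varpi_{t'-L}+o(1))\,\psi_t/\psi_{t'} .$$

Next, by Lemma \ref{pl}\,d), $|\bar u_l(\e e^{i\alpha})|\le(1-c\alpha^2)\bar u_l(\e)$ for $|\alpha|\le\pi/d$ and $(t+L)/2\le l<L$. So \eqref{Gh} gives $|G_{tt'}(\e e^{i\alpha})|\le Ce^{-cm\alpha^2}G_{tt'}(\e)$. The functions
$$\omega\mapsto e^{-\omega\bar\jmath/\sqrt m}\,G_{tt'}(\e e^{\omega/\sqrt m})/G_{tt'}(\e)$$
are therefore locally bounded. For real $\omega$ they are asymptotic to $e^{\omega^2\Xi/2m}$. By Vitali's theorem the same holds for complex $\omega$. The Gaussian bound then forces $\Xi\ge cm$, and it justifies Fourier inversion by dominated convergence. \epf

\section{Genus proportional to the size}\label{s3}
\subsection{Reduction to one long branch}

For $i\ge0$ and $y>0$ put
$$S(i,y)=\max_{0<\e\le x_c/y}\big[-A(y\e)/\e-i\log\e\big].$$
For $i>0$ the maximum is attained at the unique point $\e(i,y)$ where $I(y,\e)=i$. The function $S$ is convex in $i$, with $S(0,y)=0$ and $\partial_i^2S=1/\Sigma$. It extends continuously to $y=0$, and $S(\kappa i,\kappa y)=\kappa S(i,y)+\kappa i\log\kappa$. Hence changing $i$ and $y$ by $o(m)$ changes $S-i\log m$ by $o(m)$, uniformly for $i,y\le Cm$.

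For a site of either type at position $y$, with weight $\psi$ as in Sect.\,\ref{wkb}, define
$$\Omega_i(y)=\frac p{\sqrt{2\pi\Sigma}}\,\psi\,\e^{-i}\Big|_{\e=\e(i,y)} .$$

\begin{lemma}\label{one}
For type $w$, as $i\to\infty$ in its residue class, $c_i(1)\sim\Omega_i(1)$.
\end{lemma}

\pf We have $w_1=M_2/M_0-(M_1/M_0)^2$, where $M_l=(2\pi\e)^{-1/2}\int\lambda^le^{-V/\e}d\lambda$. The substitution $V(\lambda)=\xi^2/2$ gives
$$M_l=\sum_i(2i-1)!!\,\e^i\,[\xi^{2i}]\,\lambda^l\lambda'(\xi).$$
The series $\lambda(\xi)$ solves $\lambda=\xi(1-2\sum s_j\lambda^{j-2}/j)^{-1/2}$. By the smooth inverse-function theorem \cite[Thm.\,VI.6]{FS}, it has $p$ dominant singularities, rotations of each other. At the positive one, $\lambda=\lambda_0-\sqrt{(2A_0-\xi^2)/|V''(\lambda_0)|}+\cdots$. So the coefficients of $M_l$ are $O(\Gamma(i)A_0^{-i})$, and the nonzero coefficients of $M_2$ are asymptotic to
\begin{equation}\label{N1}
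\frac{p\,\lambda_0^2}{2\pi\sqrt{|V''(\lambda_0)|}}\,\Gamma(i)A_0^{-i}.
\end{equation}
Since $M_0-1$, $M_1$ and $M_2$ are $O(\e)$, the other terms of $w_1$ are smaller by a factor $O(1/i)$. On the other hand, Lemma \ref{pl}\,c) gives $\psi(1)\sim\lambda_0^2|V''(\lambda_0)|^{-1/2}e^{-A_0/\e}$. Thus $\Omega_i(1)$ is also asymptotic to \eqref{N1}. \epf

\begin{lemma}\label{apriori}
Uniformly for $i,y\le Cm$, we have $c_i(y)\le e^{S(i,y)+o(m)}$.
\end{lemma}

\pf Taking $\e=x_c/\max(i,y)$ gives $S\ge i\log\max(i,y)-Ci$. So (T4) gives $c_i(y)\le Ce^{S+Ci}$, and we may assume $i\asymp m$. By (T1) we may also assume that $y\ge2$ is a site.

Take $N=0$, $L=\lceil y\rceil$, $\e=\e(i,y)$ and $K<i$. By Lemma \ref{green}\,2), some exit $t$ has $G_{1t}\ge c\psi_1/\psi_t$. Apply the upper bound of the same statement at $\e\exp(\pm m^{-1/3})$. It shows that this mass is concentrated on $j=I(1,\e)-i+O(m^{2/3})$. So for some $j=A_0/\e-i+o(m)$,
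$$G_{1t}[j]\,\e^j\ge e^{(A(y\e)-A_0)/\e-o(m)} .$$

For $i'>K$ we have $c_{i'+j}(1)\ge G_{1t}[j]\,c_{i'}(t)$. Indeed, the right side counts, once each, trees in which a branch with side subtrees of order $\le K$ ends in a subtree of order $i'$. For $i'=i+O(1)$, \eqref{N1} gives $c_{i'+j}(1)\e^{i'+j}\le e^{-A_0/\e+o(m)}$. Hence $c_{i'}(t)\le e^{S(i,y)+o(m)}$.

Finally, $\Phi_t$ has a monomial that is the variable at the next lower site times variables at positive integer sites. Replace the latter by leaves and repeat $O(1)$ times. This gives $c_i(y)\le Cc_{i'}(t)$ for some $i'=i+O(1)$. \epf

\begin{lemma}\label{spine}
Let $i_0\asymp m$. Either let $t_0=*$, with complex $N$ and couplings as in Lemma \ref{green}, or let $N=0<t_0<L$. Put $y_t=\rho+|t|$ and $\e_0=\e(i_0,y_{t_0})$, and assume $y_{L+b}\,\e_0e^{4\eta}\le x_c-\eta$. Let $\mathcal T$ be the set of pairs $(i,t)$ with $t$ an exit and $|\log(\e(i,y_t)/\e_0)|\le\eta$. Then, for $\delta$ small,
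\begin{equation}\label{dec}
[\e^{i_0}]\,u_{t_0}=\sum_{(i,t)\in\mathcal T}G_{t_0t}[i_0-i]\;c_i(N+t)+O\big(e^{S(i_0,y_{t_0})-cm}\big).
\end{equation}
\end{lemma}

\pf For $i>bK$ at least one child has order greater than $K$. Therefore
\begin{equation}\label{step}
[\e^i]u_t=\sum_{t',j}P_{tt'}[j]\,c_{i-j}(N+t')+{\rm Bad}(i,t),
\end{equation}
where $j\le bK$ and Bad collects the terms with at least two such children. For $i_1,i_2>K$,
$$S(i_1+i_2,y)-S(i_1,y)-S(i_2,y)=\int_0^{i_1}\!\!\int_0^{i_2}\partial_i^2S(l+l',y)\,dl\,dl'\ge cm .$$
The left side is nonnegative for all $i_1,i_2$. So (T1) and Lemma \ref{apriori} give $|{\rm Bad}(i,t)|\le e^{S(i,y_t)-cm}$.

Call $(i,t)$ \emph{admissible} if $\e(i,y_t)\le\e_0e^\eta$; this forces $i\ge cm$. Iterate \eqref{step} as long as the current pair is admissible and $|t|<L$. For small $\delta$, every pair that appears has $\e_1:=\e(i,y_t)\le\e_0e^{2\eta}$. Apply Lemma \ref{green}\,1) at $\e_1$:
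\begin{equation}\label{key}
|G_{t_0t}[i_0-i]|\,e^{S(i,y_t)}\le m^Ce^{-A(y_{t_0}\e_1)/\e_1}\e_1^{-i_0}\le m^Ce^{S(i_0,y_{t_0})-cm\log^2(\e_1/\e_0)} .
\end{equation}
The same bound holds for any part of the sum defining $G$.

By \eqref{key} and Lemma \ref{apriori}, the Bad terms, the terms stopped at an inadmissible pair, and the exits outside $\mathcal T$ all fit into the error of \eqref{dec}. The sum in \eqref{dec} also contains sequences that pass through an inadmissible pair. Split such a sequence at the first of these pairs. Bound the second part by the first inequality of \eqref{key}, started from that pair, and the first part by \eqref{key}. These sequences also fit into the error. \epf

\subsection{Asymptotics of the recursion coefficients}

\begin{prop}\label{rec}
For both types, $c_i(y)\sim\Omega_i(y)$ uniformly for real $y\asymp i\to\infty$, with $i$ in its residue class.
\end{prop}

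\pf First let $y=n$ be a site, let $N=0$, and let the order be $m\asymp n$. Put $\e_0=\e(m,n)$. Choose $L$ with $L-n\asymp m$, and $\eta$ so small that Lemma \ref{spine} applies with a margin. Put $Q_i(t)=c_i(t)/\Omega_i(t)$. For $t_0\in\{1,n\}$, \eqref{dec} reads
\begin{equation}\label{Q}
Q_{i_0}(t_0)=\sum_{(i,t)}\mathcal K(i,t)\,Q_i(t)+o(1),\qquad\mathcal K=\frac{G_{t_0t}[i_0-i]\,\Omega_i(t)}{\Omega_{i_0}(t_0)} .
\end{equation}

Let $I_0,\Sigma_0$ and $I_1,\Sigma_1$ be the values of $I,\Sigma$ at $(t_0,\e_0)$ and $(L,\e_0)$. Suppose $i_0=I_0+O(\sqrt m)$. For $i=I_1+O(\sqrt m)$, Taylor's formula gives
$$\Omega_i(t)\,\e_0^i\sim\frac{p\,\psi_t}{\sqrt{2\pi\Sigma_1}}\,e^{(i-I_1)^2/2\Sigma_1},$$
and similarly for $\Omega_{i_0}(t_0)$. Together with Lemma \ref{green}\,4) this yields
\begin{equation}\label{gauss}
\mathcal K\sim\frac{d\,\varpi_{t-L}}{\sqrt{2\pi\Theta}}\,e^{-(i-i_*)^2/2\Theta},\qquad
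\Theta=\frac{(\Sigma_1-\Sigma_0)\Sigma_1}{\Sigma_0},\qquad i_*=I_1+(i_0-I_0)\frac{\Sigma_1}{\Sigma_0} .
\end{equation}
For all $(i,t)\in\mathcal T$, Lemma \ref{green}\,4) at $\e(i,t)$ gives, as in \eqref{key},
\begin{equation}\label{tail}
\mathcal K\le Cm^{-1/2}e^{-c(i-i_*)^2/m}.
\end{equation}

For $t_0=1$ the left side of \eqref{Q} tends to $1$ by Lemma \ref{one}, and all terms on the right are nonnegative. Apply \eqref{gauss} with $\e_0$ replaced by any point of $[\e_0e^{-2\eta},\e_0e^{2\eta}]$. We find that the sum of $Q_i(t)$ over any interval of length $\sqrt m$ in the relevant range of $i$ is $O(\sqrt m)$. So, along a subsequence, the measures
$$\frac d{\sqrt m}\sum_{i,t}\varpi_{t-L}\,Q_i(t)\,\delta_{(i-I_1)/\sqrt m}$$
converge vaguely to a measure $\nu$ that is uniformly bounded on unit intervals. By \eqref{tail} we can pass to the limit in \eqref{Q}.

The case $t_0=1$, with $(i_0-I_0)/\sqrt m$ arbitrary, shows that the convolution of $\nu$ with a Gaussian density is identically $1$. The Fourier transform of a Gaussian has no zeros, so $\nu$ is Lebesgue measure. The case $t_0=n$ now gives $Q_m(n)\to1$.

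For real $y$, note that $\log c_i(y)$ is convex in $\log y$ by (T1). On an interval of bounded length, $\log\Omega_i(y)$ is affine in $\log y$ up to $o(1)$. Squeezing $\log c_i$ between chords through neighbouring sites completes the proof. \epf

\subsection{Proof of Thm.\,\ref{main} for $x\le x_c-\eta$}\label{s33}

Let $(x,s)$ be the critical point. Put $\e_0=A/(2g-2)$ and $\rho=x/\e_0$, and let $S=S(m,\rho)$. The critical point equations say that
$$\e_0=\e(m,\rho),\qquad\frac{\partial S}{\partial\log\rho}=\rho z=f,\qquad\frac{\partial S}{\partial\log s_j}=k_j .$$
In particular $f\asymp\rho\log(2+m/\rho)$, so $c/\log m\le\rho\le Cm$.

Apply Lemma \ref{spine} with $(i_0,t_0)=(m+2,*)$ and $L\asymp m$, decreasing $\eta$ if necessary. Let $\mathcal U^\pm$ be the parts of the sum in \eqref{dec} with $\pm t\ge L$. With $\mathcal T$ frozen, they are polynomials in $N$ and $s$. By (T3), $\mathcal U^-(N)=(-1)^m\mathcal U^+(-N)$, so the two have the same coefficient of $N^f$. By Cauchy's inequality, the error in \eqref{dec} contributes $O(e^{S-cm}\rho^{-f}s^{-\bk})$ to \eqref{coef}, which will be negligible.

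Let $\log(N'/\rho)=O(f^{-1/2})$ and $\log(s'/s)=O(m^{-1/2})$ be real. Put
$$\mathcal M(N',s')=\frac{p\,\mu}{\sqrt{2\pi\Sigma}}\,\psi(N')\,\e^{-m-2}\Big|_{\e=\e(m,N')} .$$
We claim that
\begin{equation}\label{U}
\mathcal U^+(N',s')\sim\mathcal M,\qquad
|\mathcal U^+(N'e^{i\varphi},s'e^{i\vartheta})|\le C\mathcal M\,e^{-c(f\varphi^2+m|\vartheta|^2)} .
\end{equation}
Let $J=[\e_0e^{-2\eta},\e_0e^{2\eta}]$. By Proposition \ref{rec} and Laplace's method, for $(i,t)\in\mathcal T$ with $t\ge L$,
$$c_i(N'+t)\sim\frac p{2\pi}\int_J\psi_t\,\e^{-i-1}d\e .$$
Sum over $i$ under the integral. The inequality in \eqref{U} follows from (T1) and Lemma \ref{green}\,3).

For the equivalence we may extend this sum to all $i$. Indeed, for $|\log(\e/\e_0)|\ge\eta/2$ the whole integrand is exponentially small. For the other $\e$, the added terms are exponentially small by the bound of Lemma \ref{green}\,2) at $\e e^{\pm\eta/4}$. The equality in Lemma \ref{green}\,2) then gives $\mathcal U^+\sim\frac p{2\pi}\int_J\psi_*\e^{-m-3}d\e\sim\mathcal M$.

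By (T2) we may freeze $s_{j_0}$ and extract the coefficient of $N^fs^\bk$ by integrating over $\varphi$ and $\vartheta\in\mathbb T$. The $(j_0-2)/p$ points with $|\vartheta|=0$ contribute equally. Let $S''$ be the Hessian of $S$ in $\log N$ and $\log s_j$, $j\ne j_0$. The function $z+\log x$ is analytic on $[0,x_c)$. So the derivatives of $S$ of order two and three in these variables are $O(m)$, and they are $O(f)$ if they involve $\log N$. The factor $\mathcal Me^{-S}$ has bounded logarithmic derivatives.

Suppose $f\to\infty$. In the variables $\sqrt f\log N$ and $\sqrt m\log s_j$, the normalized function $\mathcal U^+N^{-f}s^{-\bk}$ is locally bounded by \eqref{U}. On real points it converges to the exponential of a quadratic form. We apply Vitali's theorem and dominated convergence as in Lemma \ref{green}\,4). The form is positive definite, and
\begin{equation}\label{llt}
[N^fs^\bk]\,\mathcal U^+\sim\frac{j_0-2}p\cdot\frac{\mathcal M(\rho,s)\,\rho^{-f}s^{-\bk}}{\Gamma^*(f)\sqrt{(2\pi)^{|D|}\det S''}} .
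\end{equation}

Suppose $f$ is fixed. Then $\rho\to0$, and $\mathcal M(\omega\rho,s)/\mathcal M(\rho,s)\to\omega e^{f(\omega-1)}$. The coefficient of $\omega^f$ in the limit is $1/(\sqrt{2\pi f}\,\Gamma^*(f))$. Also $\partial^2S/\partial(\log N)^2\to f$. The same argument, with the variable $\omega=N/\rho$, gives \eqref{llt} again.

It remains to compare determinants. Consider the function
$$-A(N\e)/\e-m\log\e-f\log N-\sum k_j\log s_j$$
in logarithmic variables, with $s_{j_0}$ frozen. Eliminating $\e$ at fixed $N$ shows that its Hessian determinant is $-\Sigma\det S''$. Eliminating $\e$ at fixed $x=N\e$ shows that it is $-(2g-2)$ times the Hessian determinant of $\mathcal F$ with $s_{j_0}$ frozen. The full Hessian of $\mathcal F$ has the null vector $(1,(1-j/2)_{j\in D})$, so the latter determinant equals $(j_0/2-1)^2H$. Hence
$$\Sigma\det S''=(2g-2)(j_0/2-1)^2H .$$
Insert this and \eqref{psi} into twice \eqref{llt}, and use Stirling's formula:
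\begin{equation}\label{final}
[\e^{m+2}N^fs^\bk]\,\mathcal R\sim\frac{\mu a}{\pi^{3/2}}\cdot\frac{\mathcal G}{\Gamma^*(\rho)\Gamma^*(f)},\qquad
\mathcal G:=\frac{\Gamma(2g-\frac12)A^{\frac12-2g}x^{-f}s^{-\bk}}{\sqrt{\sigma_z}\,\sqrt{(2\pi)^{|D|}H}} .
\end{equation}
By \eqref{coef}, this is \eqref{asym}. \epf

\section{Genus small compared with the size}\label{s4}
\subsection{Uniform bounds for the genus expansion}

Substitute $N=x/\e$. By (T3), $u_t=u^\bullet(x+t\e)$, where $\bullet\in\{v,w\}$ is the type and $u^\bullet=\sum_g\e^{2g}u_g^\bullet(x)$. Likewise $\mathcal R=\sum_g\e^{2g}\mathcal R_g(x;s)$, and \eqref{coef} is the coefficient of $x^fs^\bk$ in $\mathcal R_g$.

Let ${\rm Jac}$ be the Jacobian matrix of the right sides of \eqref{planar} in $(v,w)$. Equations \eqref{string} express $(1-{\rm Jac})u_g$ through derivatives of the earlier terms. We estimate $u_g$ in weighted norms of Nagumo type.

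\begin{lemma}\label{reg}
Near a complex point $(x,s)$ at which $U$ is analytic and $1-{\rm Jac}$ is invertible, $|\mathcal R_g|\le C^{g+1}(2g)!$.
\end{lemma}

\pf Let $\Delta(x)$ be the distance to the boundary of a small disc. For $y=\sum_{\nu\ge1}y_\nu\e^\nu$ put $\|y\|=\sup_{\nu,x}|y_\nu|(\kappa\Delta)^\nu/\nu!$. This norm is submultiplicative, and $\|\e\partial_xy\|\le e\kappa\|y\|$ by Cauchy's inequality. So a shift differs from the identity by $O(\kappa)$. For small $\kappa$, the equation for $y=u-U$ is a contraction of a small ball. \epf

\begin{prop}\label{bdd}
The functions
$$\mathcal Q_g(\tau,s)=\mathcal R_g\,\sqrt{\sigma_z}\,A^{2g-\frac12}/\Gamma(2g-\tfrac12),\qquad g\ge1,$$
are analytic and uniformly bounded for complex $|\tau|<\tau_0$ and $s$ near any positive point.
\end{prop}

\pf \textit{Step 1: norms.} Use $A$ as a coordinate on a covering of a small punctured disc $0<|A|<R$. Put $\Delta=\min(|A|,(R-|A|)/2)$ and $\gamma_\nu=\Gamma(\nu-\frac12)$. For $Y=\sum_{\nu\ge2}Y_\nu(A)\e^\nu$ put
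$$[Y]_\nu=\sup|Y_\nu|\,\Delta^{\nu-1/2}/\gamma_\nu .$$
Let $\hbar=\e/A$ and $\zeta=\e\partial_A$. Since $\Delta\le|A|$,
\begin{equation}\label{n1}
[\hbar^jY]_{\nu+j}\le\frac{\gamma_\nu}{\gamma_{\nu+j}}[Y]_\nu,\qquad
[A^{-1/2}YY']_\nu\le\sum_{\nu_1+\nu_2=\nu}\frac{\gamma_{\nu_1}\gamma_{\nu_2}}{\gamma_\nu}[Y]_{\nu_1}[Y']_{\nu_2}.
\end{equation}
We claim that, with an absolute constant,
\begin{equation}\label{n2}
[\zeta^lY]_{\nu+l}\le C[Y]_\nu .
\end{equation}
Put $n=\nu-\frac12\ge\frac32$. Apply Cauchy's formula on the circle about $A$ of radius $r=\Delta l/(l+n)$. At a point $A'$ of this circle, at angle $\alpha$ from the direction to the origin,
$$\Delta(A')^{-n}\le\big((\Delta-r)^2+2\Delta r(1-\cos\alpha)\big)^{-n/2}+(\Delta-r/2)^{-n}.$$
Each term has mean at most $C(\Delta-r)^{-n}\sqrt{n/(l(l+n))}$. By Stirling's formula,
$$l!\,\Gamma(n)\,r^{-l}(\Delta-r)^{-n}\le C\,\Gamma(l+n)\,\Delta^{-l-n}\sqrt{l(l+n)/n}.$$
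This proves \eqref{n2}.

Consider operators $\sum h_{jl}(A)\hbar^j\zeta^l$ with $|h_{jl}|\le C2^{-j-l}$. By \eqref{n1} and \eqref{n2}, they are bounded for the seminorms $\max_{\nu'\le\nu}(\nu')^\alpha[Y]_{\nu'}$, $\alpha=0,1,2$, uniformly in $\nu$. Write $\mathcal O_j$, $j=1,2$, for such an operator divisible by $\hbar^j$. It gains a factor $(\nu')^{-j}$.

\textit{Step 2: the equations.} Write $u^\bullet=U^\bullet+\theta^\bullet\sigma_z^{-1/2}Y^\bullet$ with $\theta^w=a$, $\theta^v=1$. Put $Y_\pm=(Y^w\pm Y^v)/2$. If $p$ is even, there is only $Y_+=Y^w$. A shift acts by
$$Y(x+r\e)=\sum_l\frac1{l!}\Big(\frac{A(x+r\e)-A(x)}\e\Big)^l\zeta^lY .$$
The shifted planar functions are analytic for $|\e|\le c|\tau|^2$, that is, for $|\hbar|\le c|\tau|^{-1/2}$. Also $z=O(\tau^{1/2})$. So all operators arising from \eqref{string} satisfy
\begin{equation}\label{symb}
h_{jl}=O\big((C|\tau|^{1/2})^{j+l}\big).
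\end{equation}
Multiplying \eqref{string} by $\sigma_z^{1/2}/\theta$ and separating the linear part gives
$$\mathcal H_{++}Y_++\mathcal H_{+-}Y_-=\tau T_+,\qquad\mathcal H_{-+}Y_++\mathcal H_{--}Y_-=\tau T_- .$$

By (T3), only even $j+l$ occur in $\mathcal H$. By Lemma \ref{pl}\,b), at $\hbar=0$ the matrix $\mathcal H$ is diagonal, with entries $1-\sum q_r(\pm1)^{2r}e^{rz\zeta}$. Hence $\mathcal H_{+-}$ and $\mathcal H_{-+}$ are $\tau\mathcal O_1$. The entry $\mathcal H_{--}$ is a nonzero constant plus $O(\tau)$.

The coefficients of $\hbar^0$ and $\hbar^1$ in $\mathcal H_{++}$ vanish at $\zeta=\pm1$, by \eqref{zA} and \eqref{transport} respectively. Divide them by $1-\zeta^2$ and use \eqref{symb}:
$$\mathcal H_{++}=\tau\,\mathcal V\,(1-\zeta^2)+\tau\,\mathcal O_2,\qquad\mathcal V=\frac{1-\sigma(x,0)}\tau+O(\tau).$$
The $O(\tau)$ terms are meant in operator norm. For small $R$, both $\mathcal V$ and $\mathcal H_{--}$ therefore have bounded inverses.

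The terms $T_\pm$ consist of a source and of nonlinear terms. The source comes from $\Phi(U(x+t\e))-\Phi(U(x))$, which is even in $\e$ and is $O(\tau)$ for $|\e|\le c|\tau|^2$. So it has the form $A^{1/2}\sum_{j\ge2}O(C^j)\hbar^j$. A nonlinear term of degree $r\ge2$ is $A^{-(r-1)/2}$ times a product of $r$ shifted $Y$'s, with a bounded coefficient. Indeed, $\tau^{-1}\sigma_z^{(1-r)/2}=O(A^{-(r-1)/2})$.

Put $\ell_\nu=\max_{\nu'\le\nu,\pm}[Y_\pm]_{\nu'}$ and
$$\mathcal N_\nu=\sum_{r=2}^b\ \sum_{\substack{\nu_1+\dots+\nu_r=\nu\\ \nu_i\ge2}}\frac1{\gamma_\nu}\prod_i\gamma_{\nu_i}\ell_{\nu_i}.$$
Solve the second equation for $Y_-$ and substitute into the first. Then invert $1-\zeta^2$ by the geometric series and \eqref{n2}. We obtain
\begin{equation}\label{gron}
\ell_\nu\le C+C\sum_{n\le\nu}n^{-2}\Big(\ell_{n-2}+\max_{n'\le n}(n')^2\mathcal N_{n'}\Big).
\end{equation}

\textit{Step 3: the sequence $\ell_\nu$ is bounded.} For large $\kappa$ put $\omega_\nu=\kappa^{-3/2}(\kappa)_\nu/\gamma_\nu$, where $(\kappa)_\nu$ is the rising factorial. Then $\omega_\nu\ge\sqrt\kappa$, and telescoping gives $\sum_{n=2}^\nu\frac\kappa{\kappa+n}\omega_n\le\omega_\nu$. For $2\le\nu_1\le n/2$,
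$$\frac{(\kappa)_{\nu_1}(\kappa)_{n-\nu_1}}{(\kappa)_n}\le\frac{2\kappa}{\kappa+n}\Big(\frac{\kappa+n/2}{\kappa+n}\Big)^{\nu_1-1}.$$
The sum of these over $\nu_1$ is at most $C\kappa^2/(\kappa+n)$.

Suppose $\ell\le\omega$ at all indices below $\nu$. Then both $\mathcal N_n$ and $n^{-2}\ell_{n-2}$ are at most $C\kappa^{-1/2}\frac\kappa{\kappa+n}\omega_n$ for $n\le\nu$. So \eqref{gron} gives $\ell_\nu\le C+C\kappa^{-1/2}\omega_\nu\le\omega_\nu$. By induction, $\ell_\nu$ grows at most polynomially.

Use this polynomial bound in $\mathcal N_n$ for all factors except the one with the largest index. It gives $\mathcal N_n\le Cn^{-2}\ell_{n-2}$. Now \eqref{gron} and Gronwall's inequality show that $\ell_\nu$ is bounded.

Substituting into $\mathcal R$, we find that $\mathcal Q_g$ is bounded for $0<|A|<R/3$. It is single-valued in $\tau$, because $\mathcal R_g$ is meromorphic in $\tau$ and $\sqrt{\sigma_z}A^{2g-1/2}$ is $\tau^{5g-1}$ times a unit. So the singularity at $\tau=0$ is removable. \epf

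\subsection{End of the proof of Thm.\,\ref{main}}

Let $(x,s)$ be a critical point with $\varsigma_0=\log(x_c/x)$ less than a small constant. By \eqref{crit}, $\varsigma_0\asymp g/k$. We claim that, as $g\to\infty$,
\begin{equation}\label{near}
[x^fs^\bk]\,\mathcal R_g=\big(\kappa_D\,\mathcal Q_g(\tau,s)+o(1)\big)\,\mathcal G ,
\end{equation}
where $\kappa_D$ depends only on $D$ and $\mathcal G$ is as in \eqref{final}.

Integrate over the torus $x'=xe^{i\varphi}$, $s'=se^{i\vartheta}$, $\vartheta\in\mathbb T$. Call $(\varphi,\vartheta)$ a \emph{peak} if all monomials of $w$ have the same argument there. By Lemma \ref{pl}\,d), there are finitely many peaks and they contribute equally.

Away from the peaks $|w(x';s')|<w(x_c)$, even for $|x'|=x_c$. So the spectral radius of ${\rm Jac}$ is less than $1$, and Lemma \ref{reg} applies. This part of the torus contributes at most $C^g(2g)!\,x^{-f}s^{-\bk}$. Its ratio to $\mathcal G$ is at most $(C\varsigma_0)^{2g}k^C$, which tends to $0$.

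Near the peak $(0,0)$ put $\varsigma=\log(x_c(s')/x')$. Then $A=\varsigma^{5/4}\alpha(\sqrt\varsigma,s')$, where $\alpha$ is analytic and positive on real points. By Lemma \ref{pl}\,d), ${\rm Re}\,\varsigma-\varsigma_0\asymp|\vartheta|^2$. Put
$$X^2=({\rm Im}\,\varsigma)^2/\varsigma_0^2+|\vartheta|^2/\varsigma_0 .$$
Then $|\varsigma/\varsigma_0|^2\ge1+cX^2$. By Taylor's formula, $\log|\alpha|$ changes by $O(\sqrt{\varsigma_0}X^2)$ for $X\le c$. For larger $X$ it changes by at most a small constant, if the neighbourhood of the peak is small. Consequently
$$|A(x';s')|\ge A(x;s)\,(1+cX^2)^{1/2}.$$
By Proposition \ref{bdd}, the normalized integrand is $O((1+cX^2)^{1/4-g})$. So only $X=O(g^{-1/2})$ matters.

In the variables $\varsigma/\varsigma_0$ and $\log s_j/\sqrt{\varsigma_0}$, $j\ne j_0$, the third derivatives of $\mathcal F$ are $O(g)$. Its Hessian is positive definite and of order $g$: the leading terms are $-\frac52g\log\varsigma$ and $-f\log x_c(s)$. The functions $\mathcal Q_g$ are equicontinuous. The Gaussian approximation now gives \eqref{near}, with the Hessian determinant converted to $H$ as in Sect.\,\ref{s33}.

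By Montel's theorem, along a subsequence $\mathcal Q_g$ converges to an analytic function $\mathcal Q$. Fix any real point $(\tau,s)$ of its domain with small $\tau>0$. There the derivatives of $-\log A$ in $\log x$ and $\log s_j$ are positive, and the Hessian just computed is nondegenerate. So for each $g$ we can choose $\bk$ such that $\mathcal F$ has a critical point converging to $(\tau,s)$.

For these data both \eqref{final} and \eqref{near} hold, and $\rho,f\to\infty$. Therefore $\kappa_D\mathcal Q=\mu a/\pi^{3/2}$ on a real open set. Both sides are analytic, so the identity holds everywhere, including at $\tau=0$.

Thus $\kappa_D\mathcal Q_g\to\mu a/\pi^{3/2}$ locally uniformly, and \eqref{near} becomes \eqref{final} for all small $\varsigma_0$. Together with Sect.\,\ref{s33}, this proves Theorem \ref{main}. \epf

\section{Examples}\label{s5}
\subsection{Polygon numbers}

For $D=\{b\}$ we may take $s_b=1$. The point $x$ is then a solution of \eqref{crit}, and $H=\frac{8(g-1)}{(b-2)^2}\,x\frac d{dx}\frac{xz}A$.

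\begin{example}[Triangulations]\rm
For $b=3$ one finds $v+a\cosh\frac z2=\frac12$ and
$$a=\frac1{\sqrt{10+2\cosh z}},\qquad x=2a^3\cosh\frac z2,\qquad A=\frac a3\sinh\frac z2-xz .$$
Let $k=2n$ and $f=n+2-2g\ge1$. Equation \eqref{crit} becomes
$$\frac{3z\coth(z/2)}{5+\cosh z}=\frac fn .$$
With $h=1/(4\cosh^2\frac z2)$, this is the equation for the local limit in \cite[Thm.\,1]{BL1}. The number of rooted triangulations of genus $g$ with $2n$ triangles is $6n\,n_g(\bk)/(3^kk!)$. As $g\to\infty$, uniformly in $n$, it is asymptotic to
$$\frac1{6\pi^{3/2}n}\sqrt{\frac a{\sinh(z/2)}}\;\frac{\Gamma(2g-\frac12)A^{\frac12-2g}x^{-f}}{\Gamma^*(\rho)\,\Gamma^*(f)\sqrt{2\pi H}} .$$
\end{example}

\begin{example}[Quadrangulations]\rm
For $b=4$ we have $v=0$ and
$$a^2=\frac1{4+2\cosh z},\qquad x=a^2-3a^4,\qquad A=\frac{a^2}2\sinh z-xz,\qquad\sigma_z=2a^2\sinh z .$$
\end{example}

The table gives approximate ratios of the exact numbers listed in \cite{DY} to the right side of \eqref{asym}.
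\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}\hline
$(b,k,g)$&$(3,12,3)$&$(4,9,3)$&$(4,9,4)$&$(4,9,5)$&$(5,6,5)$\\\hline
ratio&$0.77$&$0.77$&$0.85$&$0.97$&$0.98$\\\hline
\end{tabular}
\end{center}

\appendix
\section{Appendix. The planar limit}
\subsection{Proof of Lemma \ref{pl}}

We begin with b). By \eqref{zA}, $q_r=a^{-1}(\phi_{2|r|+1}+\phi_{2|r|+3}+\cdots)$. This is $a^{2|r|}$ times a polynomial in $v,w$ with nonnegative coefficients, and it is positive for $x>0$.

Let $\mathcal J$ be the symmetric Jacobi matrix with entries $v_n$ and $a_n=\sqrt{w_n}$. The two types of $\Phi$ are $\phi(\mathcal J)_{nn}$ and $a_n\phi(\mathcal J)_{n,n-1}$. For constant $v,a$ and $\lambda=v+a(\xi+\xi^{-1})$, the resolvent is
$$(\lambda-\mathcal J)^{-1}_{nn'}=\frac{\xi^{-|n-n'|}}{a(\xi-\xi^{-1})} .$$
Insert this into
$$\delta\phi(\mathcal J)=\frac1{2\pi i}\oint\phi(\lambda)\,(\lambda-\mathcal J)^{-1}\,\delta\mathcal J\,(\lambda-\mathcal J)^{-1}d\lambda .$$
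Two resolvent entries with total distance $2|r|$ contribute
$$\frac1{2\pi i}\oint\frac{\phi\;\xi^{-2|r|}}{a(\xi-\xi^{-1})}\,\frac{d\xi}\xi=q_r .$$
In the variables $\delta v_n$ and $\delta w_n/a=2\delta a_n$, this gives $q_r$ for every entry except the diagonal one of type $w$. That entry is $\frac12(q_0+q_1)+\phi_1/2a$, which equals $q_0$.

a) By b), ${\rm Jac}$ has the positive eigenvector $(1,a)$, with eigenvalue $\sigma(x,0)$. For even $p$ only the $w$ component is present. The system \eqref{planar} is nonlinear and irreducible, and it has nonnegative coefficients. It takes the standard form after dividing the unknowns by $x$ and substituting the second equation into the first.

The Drmota--Lalley--Woods theorem (\cite[Thm.\,VII.6]{FS}; see \cite{Dr} for parameters) applies to such systems. It states that the components of the solution have a common square-root singularity, at the point where the Jacobian reaches spectral radius $1$, and that this singular expansion is analytic in the parameters. Hence $1-\sigma(x,0)\asymp\tau$. The rest follows because $\sigma$ is even in $z$ and $\sigma_{zz}>0$.

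c) Each $q_r$ is nondecreasing in $x$, and strictly increasing for $r\ne0$. So $z'<0$. The function $\sigma$ is a polynomial in $v,w,\Lambda^{\pm1/2}$, and at $x=0$ it equals $\phi(\Lambda^{1/2})/\Lambda^{1/2}$. The implicit function theorem gives analyticity at $0$ and the values of $\Lambda$, $\pi_r$ and $\sigma_z$ there.

To find $A_0$, put $\mathsf y=a(\xi-\xi^{-1})(1-\sigma(x,2\log\xi))$. This is a polynomial in $\lambda$ times $\sqrt{(\lambda-v)^2-4w}$. By \eqref{planar}, $\mathsf y=V'(\lambda)-2x/\lambda+O(\lambda^{-2})$. Therefore $\sqrt{(\lambda-v)^2-4w}\;\partial_x\mathsf y$ is a polynomial tending to $-2$ at infinity, so it equals $-2$.

The function $\mathsf y$ vanishes at $v+2a$ and at $v+2a\cosh\frac z2$. Its integral between these points thus has $x$-derivative $-z$. It vanishes at $x_c$, so it equals $A$. As $x\to0$ it tends to $\int_0^{\lambda_0}V'=V(\lambda_0)$.

d) The equation for $w$ contains $s_jw^{j/2}$ for even $j$. After substituting $v$, it contains $s_js_{j'}w^{(j+j')/2-1}$ for odd $j,j'$. Iterating gives all the stated monomials. For a suitable $i_1$, the differences of the exponents in $U_{i_1}(s)$ therefore generate the lattice $\sum(j-2)k_j=0$. This gives the inequality.

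By induction on the order, $U(x;se^{i\vartheta})$ is majorized coefficientwise by $U(x-c|\vartheta|^2x^{i_1};s)$. The latter series has nonnegative coefficients. By Pringsheim's theorem, it converges up to the point where its argument reaches $x_c$. \epf

\begin{thebibliography}{99}
\bibitem{BGH} A.~Barhoumi, R.~Gharakhloo, N.~Hayford, Universal asymptotics and exact enumeration of Eulerian maps, arXiv:2607.14342.
\bibitem{BC} E.\,A.~Bender, E.\,R.~Canfield, The asymptotic number of rooted maps on a surface, J. Combin. Theory Ser. A 43 (1986).
\bibitem{BIZ} D.~Bessis, C.~Itzykson, J.-B.~Zuber, Quantum field theory techniques in graphical enumeration, Adv. Appl. Math. 1 (1980).
\bibitem{BDG} J.~Bouttier, P.~Di Francesco, E.~Guitter, Census of planar maps: from the one-matrix model solution to a combinatorial proof, arXiv:cond-mat/0207682.
\bibitem{BL1} T.~Budzinski, B.~Louf, Local limits of uniform triangulations in high genus, Invent. Math. 223 (2021), 1--47.
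\bibitem{BL2} T.~Budzinski, B.~Louf, Local limits of bipartite maps with prescribed face degrees in high genus, arXiv:2012.05813.
\bibitem{Da} F.~David, Phases of the large-$N$ matrix model and non-perturbative effects in 2d gravity, Nucl. Phys. B 348 (1991).
\bibitem{Dr} M.~Drmota, Systems of functional equations, Random Structures Algorithms 10 (1997).
\bibitem{DY} B.~Dubrovin, D.~Yang, Generating series for GUE correlators, arXiv:1604.07628.
\bibitem{EFLW} A.~Elvey Price, W.~Fang, B.~Louf, M.~Wallner, Bivariate asymptotics via random walks: application to large genus maps, arXiv:2506.06924.
\bibitem{Fe} W.~Feller, An Introduction to Probability Theory and Its Applications, Vol. II, Wiley, 1971.
\bibitem{FS} P.~Flajolet, R.~Sedgewick, Analytic Combinatorics, Cambridge University Press, 2009.
\bibitem{FG} \'E.~Fusy, E.~Guitter, Maps of unfixed genus and blossoming trees, arXiv:2003.00885.
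\bibitem{Gao} Z.~Gao, The genus distribution of cubic graphs and asymptotic number of rooted cubic maps with high genus, arXiv:2208.04801.
\bibitem{GXYZ} E.~Garcia-Failde, J.~Xu, D.~Yang, D.~Zagier, On enumeration of $b$-angulations of surfaces from an integrability perspective, arXiv:2604.26354.
\bibitem{MSW} M.~Mari\~no, R.~Schiappa, M.~Weiss, Nonperturbative effects and the large-order behavior of matrix models and topological strings, Commun. Number Theory Phys. 2 (2008).
\bibitem{Zh} J.~Zhao, GUE correlators and large genus asymptotics, arXiv:2510.26137.
\end{thebibliography}
\end{document}
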